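\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[section]{algorithm}
\usepackage{algorithmic}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\avg}{\operatorname{avg}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Exploring Simple Polygons Online with Factor Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a mobile robot with an ideal vision system in an unknown simple
polygon. Starting at a point on the boundary, the robot has to see the whole
polygon and to come back. Its tour is compared with a shortest watchman route
through the start point, which is computed with full knowledge of the polygon.
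For every $\eps>0$ we give a deterministic strategy whose tour has length
$$S\le 2\cdot\OPT+\eps,$$
where $\OPT$ denotes the length of this route. The previous competitive factors
were $26.5$, by Hoffmann, Icking, Klein and Kriegel, and $6.7$, by Tan and Wei.
No strategy can achieve a factor below $1.2825$.
\end{abstract}

\section{Introduction}\label{sec:intro}

A robot that is placed in an unfamiliar room must look around before it can do
any useful work. How far it has to walk for this purpose is one of the oldest
questions on geometric online algorithms; see, for example,
\cite{aks,dkp,ghk,hikk97,hikk01,kl}.

We use the standard model. The room is a simple polygon, $P$, and the robot is a
point that starts at a boundary point, $s$. At every moment the robot obtains
the visibility polygon of its position, and it remembers all it has seen. It has
to see each point of $P$ and to return to $s$. A closed tour with this property
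is called a \emph{watchman route}.

If $P$ is known in advance, a shortest watchman route can be found in polynomial
time; see Chin and Ntafos~\cite{cn} and Dror et al.~\cite{delm}. These
algorithms use the fact that the route has to reach the extensions of certain
edges, and that it may do so in the order given by the boundary.

Online, the robot does not know these extensions until it has reached them. In
rectilinear polygons it can guess them, and Deng et al.~\cite{dkp} obtained a
competitive factor of $\sqrt2$. For general simple polygons, the first published
proof of a constant factor is due to Hoffmann et al.~\cite{hikk97}, who achieved
$133$ and later $26.5$~\cite{hikk01}. Tan and Wei~\cite{tw} reported a factor of
$6.7$. These strategies treat vertices that hide something on their left
separately from those that hide something on their right. The best lower bound,
by Hagius et al.~\cite{hil}, is only $1.2825$. It has been open whether the true
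factor is anywhere near this value. For polygons with holes there is no constant
factor~\cite{aks}; see also~\cite{ghk}.

In this paper we show that a factor of $2$ can be achieved, with an additive
constant that is as small as we like. This removes most of the gap, but we do
not determine the optimal factor. As usual in this area, we count only the
length of the tour, and not the time needed to compute it.

Our strategy is based on \emph{convex body chasing}, a problem introduced by
Friedman and Linial~\cite{fl}: A sequence of convex sets is presented, and a
point has to visit each set before the next one is revealed. Bubeck et
al.~\cite{bklls} used the Steiner point for nested sets. Sellke~\cite{se} and
Argue et al.~\cite{aggt} applied it to the work function, and Sellke's
\emph{functional Steiner point} is $2$-competitive in the plane. We take from
him the definition of this point as an average of minimizers, and the estimate
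in Lemma~\ref{lem:steiner}.

Two further steps are needed. First, an average of points of a polygon may lie
outside the polygon. We replace it with a geodesic barycenter and prove that the
walls do not increase the factor. Second, the robot has to make up the sequence
of sets on its own. We show that it can do so in such a way that the optimal
tour visits the sets in the same order. Both kinds of vertices are then handled
in a single pass.

Section~\ref{sec:def} fixes the model and recalls some facts on shortest paths.
In Section~\ref{sec:chase} we present and analyze the strategy for chasing. In
Section~\ref{sec:explore} we use it to explore a polygon.

\section{Definitions}\label{sec:def}

\begin{definition}
The polygon $P$ includes its boundary, $\partial P$. A point $x$ \emph{sees} a
point $y$ if the segment $xy$ lies in $P$. By $\OPT$ we denote the length of a
shortest closed tour in $P$ through $s\in\partial P$ from which every point of
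$P$ is seen. A strategy is \emph{$c$-competitive} if its tour is never longer
than $c\cdot\OPT$ plus a constant.
\end{definition}

We assume general position: No three vertices of $P$ are collinear, and $s$ lies
on the line through an edge only if it lies on this edge.

Shortest paths in $P$ are called \emph{geodesics}, and $d(x,y)$ denotes the
length of the geodesic from $x$ to $y$. Convexity of sets and functions always
refers to geodesics. Angles at boundary points are measured inside $P$, so they
may exceed $\pi$ at a reflex vertex. The space $(P,d)$ is a CAT(0) space, and we
use the following standard facts; see \cite[Part~II]{bh}.

\begin{itemize}
\item[(G1)] Geodesics are unique and bend only at vertices. Two geodesics that
  leave a point $u$ combine to a geodesic if and only if they form an angle of
  at least $\pi$. The first direction of the geodesic from $u$ to $x$ depends
  continuously on $x\ne u$.
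\item[(G2)] The distance $d$ is convex on $P\times P$. The function
  $\frac12d(\cdot,x)^2$ is \emph{strongly convex}; that is, along a unit speed
  geodesic with parameter $t$ it remains convex after subtracting $\frac12t^2$.
  The projection onto a closed convex set does not increase distances.
\item[(G3)] Let $\xi$ be a unit vector at $y$ that points into $P$. For $x\ne y$
  let $\varphi(x)$ be the angle between $\xi$ and the geodesic from $y$ to $x$,
  and put
  $$h(x):=d(y,x)\cdot\cos\min\{\varphi(x),\pi\},\qquad h(y):=0 .$$
  Then $\frac12d(y+t\xi,x)^2$ has the right derivative $-h(x)$ at $t=0$.
\end{itemize}

\begin{definition}
Let $\Omega\subseteq P$ be a simple polygon that is bounded by a segment, $c$,
and a piece of $\partial P$. We call $H=(P\setminus\Omega)\cup c$ a
\emph{half-polygon} with \emph{base} $c$ and \emph{rear} $\Omega$.
\end{definition}

The sets $H$ and $\Omega$ are closed and convex. They cover $P$ and intersect in
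$c$. The base may touch $\partial P$ on the side of $H$.

Let $y\in\Omega$, and let $V$ be the visibility polygon of $y$ in $\Omega$
without its one-dimensional parts. The components of $\Omega\setminus V$ are the
\emph{shadows} of $y$. Each shadow is cut off by a segment, its \emph{window},
that lies on a ray from $y$ and begins at a reflex vertex, its \emph{anchor}.
Every geodesic from $y$ to the shadow or to its window passes through the
anchor. If $c\subseteq V$, the closure of each shadow is the rear of a
half-polygon that contains $H$ and has the window as its base.

\section{Chasing Half-Polygons}\label{sec:chase}

In this section the polygon is known, and the robot is given a sequence of
half-polygons $H_1,\ldots,H_T$, called \emph{requests}. It has to enter each of
them before it learns the next one, and finally it returns to $s$. It suffices
for us to consider requests that do not contain the current position.

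\subsection{A Chasing Strategy}

For a function $w$ on $P$ and a half-polygon $H$ let
$$w^H(x):=\min_{p\in H}\,\bigl(w(p)+d(p,x)\bigr).$$
We put $w_0:=d(s,\cdot)$ and $w_t:=w_{t-1}^{H_t}$. Thus, $w_t(x)$ is the length
of a shortest path from $s$ to $x$ that visits $H_1,\ldots,H_t$ in this order.
Every function obtained from $w_0$ by finitely many half-polygons is called a
\emph{work function}. Work functions are 1-Lipschitz and, by (G2), convex.
Moreover, $w^H\ge w$ holds everywhere, and $w^H=w$ holds on $H$.

Given a continuous function $w$ on $P$ and a vector $v\in\mathbb R^2$, let
$$f_v(x):=w(x)-\ip vx,\qquad W(v):=\min_{x\in P}f_v(x).$$
The function $W$ is concave and Lipschitz. At almost every $v$ it is
differentiable, and there $f_v$ has the unique minimizer $x_v=-\nabla W(v)$.

\begin{definition}
The points $x_v$ with $|v|<1$ are the \emph{particles} of $w$. We write $\avg$
for the average over $v$ in the unit disk, and we ignore null sets of particles.
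The \emph{level} of $w$, $M(w)$, is the average of $W$ over the unit circle. The
\emph{center} of $w$ is the point of $P$ that minimizes
$$F(y):=\tfrac12\avg d(y,x_v)^2 .$$
\end{definition}

The center is the barycenter of the particles in the sense of~\cite{st}. It is
unique because $F$ is strongly convex. By (G2), it lies in every closed convex
set that contains the particles. All particles of $w_0$ are at $s$, and
$M(w_0)=0$. Our strategy just follows the center; see
Algorithm~\ref{alg:chase}.

\begin{algorithm}[ht]
\caption{GeoSteiner}\label{alg:chase}
\begin{algorithmic}
\STATE \textbf{GeoSteiner($H$):}
\STATE \quad $w:=w^H$;
\STATE \quad Walk along the geodesic to the center of $w$;
\end{algorithmic}
\end{algorithm}

\subsection{The Analysis of GeoSteiner}

We want to show that each move is paid for by twice the increase of the level.
When $w$ is replaced with a function $w'$, we mark everything that belongs to
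$w'$ with a prime, and we write $\Delta M:=M(w')-M(w)$.

\paragraph*{How Particles Move}~\\
The first lemma is Sellke's estimate~\cite{se}. It concerns the ordinary average
of the particles in the plane.

\begin{lemma}\label{lem:steiner}
If $w\le w'$ are continuous, then $|\avg(x'_v-x_v)|\le2\Delta M$.
\end{lemma}
\begin{proof}
By the divergence theorem,
$\avg x_v=-\frac1\pi\int_{|\theta|=1}W(\theta)\,\theta\,d\theta$, and likewise
for $w'$. Since $W'\ge W$, the difference has norm at most
$\frac1\pi\int_{|\theta|=1}(W'-W)\,d\theta=2\Delta M$.
\end{proof}

A linear function is not convex along geodesics, so $f_v$ need not be convex.
The following weaker property is all we need.

\begin{lemma}\label{lem:connected}
If $w$ is a work function and $|v|<1$, every sublevel set of $f_v$ is connected.
\end{lemma}
\begin{proof}
For a fixed point $p$, the function $g_p(x):=d(p,x)-\ip v{x-p}$ increases along
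every geodesic that starts at $p$. Hence its nonempty sublevel sets are
connected and contain $p$. This proves the claim for $w_0$.

Suppose the claim holds for $w$, and let $w'=w^H$, where $H$ has base $c$. Let
$A=\{f_v\le\lambda\}$. On the segment $c$ the function $f_v$ is convex, so
$A\cap c$ is connected or empty. It follows that $A\cap H$ is connected.
Otherwise, it would split into two nonempty closed parts, one of which avoids
$c$, and this part would be both open and closed in $A$. Now
\begin{equation}\label{eq:fprime}
f'_v(x)=\min_{p\in H}\,\bigl(f_v(p)+g_p(x)\bigr).
\end{equation}
Thus, $\{f'_v\le\lambda\}$ is the union, over $p\in A\cap H$, of the connected
sets $\{g_p\le\lambda-f_v(p)\}$, each of which contains $p$. This union is
connected.
\end{proof}

\begin{lemma}\label{lem:move}
Let $w$ be a work function and $w'=w^H$, where $H$ has base $c$. If $x_v\in H$,
then $x'_v=x_v$. Otherwise, $x'_v\in c$.
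\end{lemma}
\begin{proof}
By \eqref{eq:fprime}, $x'_v$ is the unique minimizer of $f_v$ on $H$. This gives
the first claim. If $x_v\notin H$, the connected set $\{f_v\le f_v(x'_v)\}$
contains both $x_v$ and $x'_v$, so it contains a point of $c$. This point
minimizes $f_v$ on $H$, and therefore it is $x'_v$.
\end{proof}

In particular, the new center lies in $H$, so GeoSteiner does serve the request.
A particle that moves is in the rear of $H$ both before and after the move. A
region without particles stays empty as long as the later bases avoid it.

If $\tilde H\supseteq H$ is another half-polygon, then
$(w^{\tilde H})^H=w^H$. In the analysis we may therefore insert
\emph{auxiliary requests} that contain $H$ before we request $H$ itself. This
does not change the outcome, and the increases of the level add up to
$\Delta M$.

\paragraph*{Particles behind Corners}~\\
The next lemma is a version of Lemma~\ref{lem:steiner} for geodesic distances.

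\begin{lemma}\label{lem:radial}
Let $w$ be a work function and $w'=w^H$. If $u$ is an endpoint of the base of
$H$, then
$$\bigl|\avg\bigl(d(u,x'_v)-d(u,x_v)\bigr)\bigr|\le2\Delta M .$$
\end{lemma}
\begin{proof}
Let $c$ be the base and $\Omega$ the rear of $H$. We use induction on the number
of vertices of $P$, other than $u$, on the piece of $\partial P$ that bounds
$\Omega$.

First, we empty the shadows of $u$ in $\Omega$, if there are any, by one
auxiliary request each. In the closure of a shadow with anchor $u'$ we have
$d(u,x)=d(u,u')+d(u',x)$. The induction hypothesis applies to this shadow and
$u'$. So each of these requests changes $\avg d(u,x_v)$ by at most twice the
increase of the level. From now on, all particles in $\Omega$ are visible from
$u$.

Next, we divide the angle of $\Omega$ at $u$ into $k$ equal parts of size
$\eta\le2\pi/k$. Each dividing ray, up to its first point on the boundary, cuts
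off a part of $\Omega$ on the side away from $c$. We request the corresponding
half-polygons in angular order, and finally $H$. Consider one of these steps,
and let $\tau$ be the unit direction of its base as seen from $u$. A particle
that moves ends on the base, where $d(u,x)=\ip\tau{x-u}$. It starts at a visible
point whose direction differs from $\tau$ by at most $\eta$, and there
$$0\le d(u,x)-\ip\tau{x-u}\le\tfrac12D\eta^2,$$
where $D$ is the diameter of $P$. By Lemma~\ref{lem:steiner}, the step changes
$\avg d(u,x_v)$ by at most twice the increase of the level plus
$\frac12D\eta^2$. The $k$ error terms add up to at most $2\pi^2D/k$, and $k$ is
arbitrary.
\end{proof}

We measure how strongly the particles pull at a point $y$ by the \emph{slope}
of $F$. With $h$ as in (G3), it is
$$\sigma(y):=\max\Bigl\{0,\ \sup_\xi\,\avg h(x_v)\Bigr\};$$
that is, the largest rate at which $F$ decreases at $y$. The slope vanishes at
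the center. If a strongly convex function $G$ has its minimum at $z$, then
\begin{equation}\label{eq:slope}
d(y,z)\le\mbox{slope of $G$ at $y$}.
\end{equation}
Indeed, with $r=d(y,z)$ and slope $\rho$ we have
$G(z)\ge G(y)-\rho r+\frac12r^2$ and $G(y)\ge G(z)+\frac12r^2$.

\begin{lemma}\label{lem:pull}
Let $w$ be a work function and $w'=w^H$, where $H$ has base $c$ and rear
$\Omega$. Suppose that $y$ lies in a triangle in $\Omega$ with side $c$, but not
in the relative interior of $c$. Then
$$\sigma'(y)\le\sigma(y)+2\Delta M .$$
\end{lemma}
\begin{proof}
Fix a direction $\xi$ at $y$. It suffices to show that $\avg h(x_v)$ grows by at
most $2\Delta M$.

Angles greater than $\pi$ occur only if $y$ is a reflex vertex. In this case,
the first directions of the geodesics from $y$ to $H$ form an interval, $J$. All
new particles lie in $H$, so turning $\xi$ towards $J$ does not decrease
$\avg h(x'_v)$, and we may assume $\xi\in J$. If $y\notin c$, then $J$ is the
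angle under which $y$ sees $c$, which is less than $\pi$. If $y$ is an endpoint
of $c$, and $c$ forms an angle of at least $\pi$ with $\xi$, then
$h=-d(y,\cdot)$ on $\Omega$, and Lemma~\ref{lem:radial} completes the proof.
Thus, at a reflex vertex we may assume that all directions towards $c$ form an
angle of less than $\pi$ with $\xi$.

We proceed in three stages. In each of them, $\avg h(x_v)$ grows by at most
twice the increase of the level.
\begin{enumerate}
\item We empty the shadows of $y$ in $\Omega$ by auxiliary requests. In the
  closure of a shadow with anchor $u$ we have $h(x)=A+B\cdot d(u,x)$ with
  constants $A$ and $B$, $|B|\le1$. So Lemma~\ref{lem:radial} applies.
\item Suppose that $\Omega$ contains directions at $y$ that form an angle of
  more than $\pi$ with $\xi$. Then the segment from $y$ in direction $-\xi$ cuts
  off a part of $\Omega$ on which $h=-d(y,\cdot)$, and $c$ lies on the other
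  side. We empty this part by an auxiliary request and use
  Lemma~\ref{lem:radial} with $u=y$.
\item We request $H$. Now every particle that moves is visible from $y$ and has
  $\varphi\le\pi$, both before and after the move. At such points
  $h(x)=\ip\xi{x-y}$, so Lemma~\ref{lem:steiner} applies.\qedhere
\end{enumerate}
\end{proof}

\paragraph*{An Upper Bound on the Path Length}~\\
The base of a request need not be visible from the robot's position. We overcome
this by moving an imaginary point from triangle to triangle. The following lemma
shows that the slope pays for its way. It is the usual estimate for a proximal
step; compare~\cite{ma}.

\begin{lemma}\label{lem:slide}
Suppose that all particles lie in a half-polygon with base $c$, and that $y$
lies in its rear. Then there is a point $z\in c$ with
$d(y,z)+\sigma(z)\le\sigma(y)$.
\end{lemma}
\begin{proof}
We may assume $y\notin c$. For $0\le\lambda\le1$ let $y_\lambda$ be the
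minimizer of the strongly convex function
$$G_\lambda:=\lambda F+\tfrac12(1-\lambda)\,d(y,\cdot)^2 .$$
Since $P$ is compact and the minimizer is unique, $y_\lambda$ depends
continuously on $\lambda$. It runs from $y$ to the center, so $z:=y_\lambda$
lies on $c$ for some $\lambda>0$. Let $r=d(y,z)$. The slope of $G_\lambda$ at
$y$ is $\lambda\sigma(y)$, and \eqref{eq:slope} yields $r\le\lambda\sigma(y)$.
Because $z$ minimizes $G_\lambda$, we have $\lambda\sigma(z)\le(1-\lambda)r$.
Hence $r+\sigma(z)\le r/\lambda\le\sigma(y)$.
\end{proof}

\begin{lemma}\label{lem:step}
Let $w$ be a work function with center $b$, let $b\notin H$, and let $b'$ be the
center of $w'=w^H$. Then $d(b,b')\le2\Delta M$.
\end{lemma}
\begin{proof}
Triangulate the rear of $H$. In the dual tree, take a shortest sequence of
triangles $\triangle_1,\ldots,\triangle_k$ that leads from a triangle containing
$b$ to the triangle at the base, $c$. Let $c_i$ be the common side of
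$\triangle_i$ and $\triangle_{i+1}$, and let $c_k=c$. The $c_i$ are the bases of
half-polygons $\tilde H_1\supseteq\cdots\supseteq\tilde H_k=H$. We request them
in this order. Let $\sigma_i$ and $M_i$ be the slope and the level after the
$i$th request.

We start with $y_0=b$, where $\sigma_0(y_0)=0$. In general, $y_{i-1}$ will lie
in $\triangle_i$, but not in the relative interior of $c_i$. By
Lemmas~\ref{lem:pull} and~\ref{lem:slide} there is a point $y_i\in c_i$ with
$$d(y_{i-1},y_i)+\sigma_i(y_i)\le\sigma_{i-1}(y_{i-1})+2(M_i-M_{i-1}).$$
Summing up gives $d(b,y_k)+\sigma_k(y_k)\le2\Delta M$, and
$d(y_k,b')\le\sigma_k(y_k)$ holds by \eqref{eq:slope}.
\end{proof}

It remains to account for the way home.

\begin{lemma}\label{lem:home}
The center $b$ of a work function $w$ satisfies $d(b,s)\le2\,(w(s)-M(w))$.
\end{lemma}
\begin{proof}
By \eqref{eq:slope} we have $d(b,s)\le\sigma(s)\le\avg d(s,x_v)$. Take a segment
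$c$ from $s$, with unit direction $\tau$, that divides $P$ into two simple
polygons. Request both of them, and call the result $w'$. Then $w'(s)=w(s)$, and
all particles of $w'$ lie on $c$. Two applications of Lemma~\ref{lem:radial}
give
$$\avg d(s,x_v)\le\ip\tau{\avg(x'_v-s)}+2\,(M(w')-M(w)).$$
The function $w(s)+d(s,\cdot)$ is at least $w'$. It has level $w(s)$, and all
its particles are at $s$. By Lemma~\ref{lem:steiner}, the first term on the
right is at most $2\,(w(s)-M(w'))$.
\end{proof}

Adding Lemma~\ref{lem:step} for all requests and Lemma~\ref{lem:home}, we obtain
the result of this section.

\begin{theorem}\label{thm:chase}
Suppose that no request contains the position at which the robot receives it.
Then GeoSteiner serves $H_1,\ldots,H_T$ and returns to $s$ on a tour of length
at most $2\,w_T(s)$.
\end{theorem}

\section{Exploring Simple Polygons}\label{sec:explore}

Now $P$ is unknown. By $\Pi$ we denote the path that the robot has walked so
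far, including $s$. We say that $p$ is \emph{directly seen} if some point
$x\in\Pi$ sees $p$ and the relative interior of $xp$ contains no vertex.

\subsection{An Exploration Strategy}

\begin{definition}
A \emph{corner} is a pair $\kappa=(u,e)$ of a reflex vertex $u$ and an edge $e$
at $u$. For $x\ne u$ let $\angle_\kappa(x)$ be the angle between $e$ and the
geodesic from $u$ to $x$. For $\alpha$ strictly between $0$ and the interior
angle at $u$ let
$$H_\kappa(\alpha):=\{u\}\cup\{x:\angle_\kappa(x)\le\alpha\}.$$
This is a half-polygon whose base leaves $u$ at angle $\alpha$. We call
$E_\kappa:=H_\kappa(\pi)$ the \emph{pocket} of $\kappa$, and its base the
\emph{cut}.
\end{definition}

The cut extends $e$ beyond $u$. By general position, it contains no vertex other
than $u$, and it ends in the interior of an edge. An inner point of $e$ is
visible only from $E_\kappa$, because a segment from this point that reaches the
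cut must lie on the line through $e$. Thus, \emph{every watchman route meets
every pocket}.

\begin{definition}
Let $\alpha_\kappa$ be the minimum of $\angle_\kappa$ on $\Pi$, and
$\alpha_\kappa:=0$ if $u\in\Pi$. The corner $\kappa$ is \emph{pending} if
$\alpha_\kappa\ge\pi$, and it is \emph{active} if, in addition, $u$ is directly
seen. The \emph{estimate} of a pending corner, $C_\kappa$, is the closure of the
union of all $H_\kappa(\alpha)$ with $\alpha<\alpha_\kappa$.
\end{definition}

The estimate is convex and contains the pocket. As the robot walks, the angles
$\alpha_\kappa$ can only decrease. At most one corner of each vertex is pending
at the start.

We parametrize $\partial P$ clockwise from $s$ to $s$. A half-polygon that does
not contain $s$ meets $\partial P$ in an interval, its \emph{arc}. This applies
to $H_\kappa(\alpha)$ for $\alpha<\alpha_\kappa$ and, by general position, to
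the pockets of pending corners. The arc of $C_\kappa$ is defined as the closure
of the union of the arcs of these $H_\kappa(\alpha)$.

Our strategy always works on the active corner whose arc \emph{begins} first.
This is not necessarily the first vertex along the boundary. If $e$ precedes
$u$, then $u$ is the end of the arc, and its beginning may be far away.

Let $\kappa=(u,e)$ be this corner. Let $ug$ be the limit of the bases of
$H_\kappa(\alpha)$ as $\alpha$ increases to $\alpha_\kappa$. Some point
$x\in\Pi$ sees $u$ at angle $\alpha_\kappa$. Indeed, if the minimum is attained
in a shadow of $u$, then $\Pi$ crosses the window of this shadow, because $u$ is
directly seen. So the robot has seen all of $ug$. Given a step size $\delta>0$,
we distinguish two cases.

\medskip\noindent
\textbf{Case 1:} The segment $ug$ does not meet $\Pi$. Then $x$ lies beyond $g$,
so $g$ is a vertex that the line of sight touches on the side of $e$, and $ug$
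is a diagonal of $P$. We request the half-polygon $H:=C_\kappa$.

\medskip\noindent
\textbf{Case 2:} The segment $ug$ meets $\Pi$. For $\alpha$ slightly less than
$\alpha_\kappa$, the base of $H_\kappa(\alpha)$ is a segment $ug'$, where $g'$
lies on an edge containing $g$. We move $g'$ along this edge until
$|gg'|=\delta$ or until $ug'$ meets a vertex other than $u$. For the final angle
$\alpha$ we request $H:=H_\kappa(\alpha)$. The triangle $ugg'$ lies in $P$ and
contains a point of $\Pi$, so the robot has seen it.

\medskip
In both cases $H$ is disjoint from $\Pi$, and every point of $C_\kappa$ is
within distance $\delta$ of $H$. In Case~2 the request may be slightly smaller
than the pocket, which the robot does not know. This is the source of the
additive $\eps$. Algorithm~\ref{alg:explore} shows the complete strategy. We
call one pass through its loop a \emph{round}.

\begin{algorithm}[ht]
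\caption{PocketChase}\label{alg:explore}
\begin{algorithmic}
\STATE $w:=d(s,\cdot)$;
\WHILE{there is an active corner}
  \STATE Choose an active corner $\kappa$ such that the arc of $C_\kappa$ begins
         as early as possible;
  \STATE $N:=$ number of directly seen vertices;
  \STATE $\delta:=\eps/\bigl(4N^2(N+1)^2\bigr)$;
  \STATE Determine $H$ according to Case 1 or Case 2;
  \STATE GeoSteiner($H$);
\ENDWHILE
\STATE Walk along the geodesic to $s$;
\end{algorithmic}
\end{algorithm}

\subsection{The Analysis of PocketChase}

We first check that the robot can carry out the strategy and that it sees the
whole polygon. Then we compare the requests with an optimal tour.

\begin{lemma}\label{lem:online}
PocketChase uses only the part of $P$ that has been seen, and it stops after
finitely many rounds.
\end{lemma}
\begin{proof}
Let $K$ be the closed set of points seen from $\Pi$. We claim that $K$ is
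convex. Let $z\notin K$. Then $\Pi$ lies in a single shadow of $z$. Let $p\in K$
be seen from $x\in\Pi$, and move a point from $x$ straight to $p$. Its direction
from $z$ is that of the window at first, and it can turn only to the side away
from the shadow. It turns by less than $\pi$, since otherwise $z$ would lie on
$xp$. Hence the geodesics from $z$ to any two points of $K$ form an angle of
less than $\pi$, and $z$ is not on the geodesic between them. This proves the
claim.

Thus, the robot knows all geodesics between points of $K$. For a directly seen
vertex it knows the directions of the geodesics to $\Pi$. It also knows whether
a corner at this vertex is pending. This is the case exactly if the edge has not
been seen near the vertex, except edge-on. The endpoints of the arcs of active
corners and the bases of all requests lie in $K$. Outside $H$, the minimum that
defines $w^H$ is attained on the base of $H$. So the robot can evaluate $w$ on
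$K$. By Lemma~\ref{lem:move} every particle lies at $s$ or on a base. Therefore,
the center lies in $K$ and can be determined there.

A request is disjoint from $\Pi$ and is then entered, so no set is requested
twice. Only finitely many possible requests have a base that contains two
vertices. In every other round, we remove from the arc of $C_\kappa$ a piece of
length $\delta$, and $\delta$ is bounded from below because $N$ is at most the
number of vertices.
\end{proof}

The next lemma shows that whatever is still hidden lies behind an active corner.

\begin{lemma}\label{lem:hidden}
If $p\in P$ is not directly seen, there is an active corner $\kappa=(u,e)$,
$u\ne p$, such that all geodesics from $p$ to $\Pi$ pass through $u$ and
$\angle_\kappa(p)+\pi\le\alpha_\kappa$.
\end{lemma}
\begin{proof}
Consider $p$ and those vertices outside $\Pi$ that lie on all geodesics from $p$
to $\Pi$. Let $u$ be the one farthest from $p$. The first directions of the
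geodesics from $u$ to $\Pi$ form a connected set. If there is more than one,
there are infinitely many, and one of them points to no vertex. If there is only
one, then by the choice of $u$ its ray reaches $\Pi$ no later than the next
vertex. In both cases $u$ is directly seen, so $u\ne p$.

For every $x\in\Pi$, the geodesics from $u$ to $p$ and to $x$ form an angle of
at least $\pi$. So $u$ is a reflex vertex. Its interior angle is less than
$2\pi$, and hence all of $\Pi$ lies on the same side of the geodesic to $p$. If
$e$ is the edge on the other side, we have
$\angle_\kappa(x)\ge\angle_\kappa(p)+\pi$ for all $x\in\Pi$.
\end{proof}

Consequently, all of $P$ has been seen when PocketChase leaves its loop.

\begin{lemma}\label{lem:cover}
The arc of the pocket of a pending corner is contained in the arc of the
estimate of some active corner.
\end{lemma}
\begin{proof}
Let $\lambda$ be a pending corner with vertex $p$. If $p$ is directly seen,
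$\lambda$ itself is active. Otherwise, let $\kappa=(u,e)$ be given by
Lemma~\ref{lem:hidden}. The geodesic from $p$ to $s$ passes through $u$, so
$\angle_\lambda(u)\ge\pi$. Equality is impossible, because the cut of $\lambda$
contains no second vertex. Thus $u\notin E_\lambda$.

Suppose that some $z\in E_\lambda$ had
$\angle_\kappa(z)\ge\angle_\kappa(p)+\pi$. By (G1), the geodesic from $z$ to $p$
would pass through $u$, contradicting the convexity of $E_\lambda$. Hence
$\angle_\kappa<\alpha_\kappa$ holds on $E_\lambda$, and the claim follows.
\end{proof}

\paragraph*{The Order of the Pockets}~\\
Let $E_1,\ldots,E_k$ be the pockets of the corners that are pending at the
start. We sort them by the \emph{ends} of their arcs. If two arcs have the same
end, the smaller pocket comes first. The following lemma is a variant of the
well-known fact that a shortest watchman route follows the
boundary~\cite{cn,delm}. We include a proof, because we need it for all pockets
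and not only for the minimal ones.

\begin{lemma}\label{lem:order}
There are points $p_j\in E_j$ with
$$d(s,p_1)+d(p_1,p_2)+\cdots+d(p_k,s)\le\OPT .$$
\end{lemma}
\begin{proof}
By compactness it suffices to prove this up to an arbitrarily small error. Every
watchman route meets all $E_j$. So we can take a polygonal tour, barely longer
than $\OPT$, that enters the interior of every $E_j$, touches $\partial P$ only
at its start and end $s$, and crosses itself and the cuts in general position.
Its image is a connected plane graph, $\Gamma$. All degrees of $\Gamma$ are
even, so it has no bridge. Let $\omega$ be the clockwise walk from $s$ to $s$
around the outer face of $\Gamma$. It uses every edge at most once, so it is no
longer than the tour. Between $\partial P$ and $\omega$ lies an open disk.

Follow the cut of $E_j$ from the end of its arc until it first meets $\Gamma$.
This gives a crosscut, $\gamma_j$, of the disk, which ends at some point
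$\omega(\beta_j)\in E_j$. Let $j<l$. If $\gamma_j$ and $\gamma_l$ do not cross,
then $\beta_j\le\beta_l$. If they cross, the cut of $E_l$ enters $E_j$ at the
crossing. It stays there, because two segments cross only once, and so
$\omega(\beta_l)\in E_j$.

Thus, $t_j:=\min_{l\ge j}\beta_l$ satisfies $\omega(t_j)\in E_j$, and
$t_1\le\cdots\le t_k$. We take $p_j:=\omega(t_j)$.
\end{proof}

Let $j(t)$ be the smallest index of a pocket whose corner is pending at the
beginning of round $t$. Clearly, $j(t)$ never decreases. The robot need not know
this pocket, but it always heads for it.

\begin{lemma}\label{lem:first}
If $\kappa$ is chosen in round $t$, then $E_{j(t)}\subseteq C_\kappa$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:cover}, the arc of $E_{j(t)}$ begins no earlier than the arc
of some active estimate, and hence no earlier than the arc of $C_\kappa$. Since
$\kappa$ is pending, the arc of $E_{j(t)}$ ends no later than the arc of
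$E_\kappa$, and hence no later than the arc of $C_\kappa$. So the convex set
$C_\kappa$ contains the arc of $E_{j(t)}$. Then it also contains the cut, and
with it the whole pocket.
\end{proof}

\paragraph*{Competitive Factor}~\\
We now have all ingredients for our main result.

\begin{theorem}\label{thm:main}
For every $\eps>0$, PocketChase explores an unknown simple polygon from a
boundary point on a closed tour of length
$$S\le2\cdot\OPT+\eps .$$
\end{theorem}
\begin{proof}
We already know that the strategy stops and that it has seen all of $P$ by then.
Let $H_1,\ldots,H_T$ be the requests. None of them contains the position at
which it is made, so $S\le2\,w_T(s)$ holds by Theorem~\ref{thm:chase}. It
remains to show $w_T(s)\le\OPT+\eps/2$.

Take the points of Lemma~\ref{lem:order}. The closed tour through
$s,p_{j(1)},\ldots,p_{j(T)}$ has length at most $\OPT$, because $j(t)$ never
decreases. Call round $t$ \emph{bad} if $p_{j(t)}\notin H_t$. By
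Lemma~\ref{lem:first}, $p_{j(t)}$ lies in the estimate of the chosen corner. So
in a bad round a detour of length at most $2\delta$ takes the tour into $H_t$
and back. With these detours, the tour visits $H_1,\ldots,H_T$ in this order.

Let us count the bad rounds. Suppose that round $t$ is bad and that $\kappa$ was
chosen in it. Afterwards $C_\kappa\subseteq H_t$ holds for as long as $\kappa$
is pending, so $p_{j(t)}\notin C_\kappa$. By Lemma~\ref{lem:first}, the pair
$(\kappa,j(t))$ does not occur in any later round.

Now consider the rounds that begin with exactly $N$ directly seen vertices. At
most $N$ different corners are chosen in them. Further, the vertex $u$ of a
corner that has ceased to be pending is directly seen: Either $u\in\Pi$, or the
geodesics from $u$ to $\Pi$ have more than one first direction, and hence
infinitely many. So $j(t)$ takes at most $N+1$ values in these rounds, and at
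most $N(N+1)$ of them are bad. Altogether, the detours have length at most
$$\sum_{N\ge1}N(N+1)\cdot\frac{2\eps}{4N^2(N+1)^2}
  =\frac\eps2\sum_{N\ge1}\frac1{N(N+1)}=\frac\eps2 .\qedhere$$
\end{proof}

\section{Summary}\label{sec:summary}

We have presented a strategy, PocketChase, that explores an unknown simple
polygon on a tour of length at most $2\cdot\OPT+\eps$. It turns the unexplored
corners into a sequence of half-polygons that an optimal tour visits in the same
order, up to small detours. It then chases this sequence with a geodesic version
of the functional Steiner point. The optimal competitive factor is now known to
lie between $1.2825$ and $2$.

Its exact value remains open. Our analysis of GeoSteiner holds for arbitrary
half-polygons, whereas the requests of PocketChase move around the boundary in
one direction. A strategy that exploits this might get below $2$. It would also
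be interesting to know whether the factor $2$ is possible for a start point in
the interior, and how fast the centers can be computed.

\begin{thebibliography}{99}\small

\bibitem{aks}
S.~Albers, K.~Kursawe, and S.~Schuierer.
Exploring unknown environments with obstacles.
\emph{Algorithmica}, 32:123--143, 2002.

\bibitem{aggt}
C.~J. Argue, A.~Gupta, G.~Guruganesh, and Z.~Tang.
Chasing convex bodies with linear competitive ratio.
In \emph{Proc. SODA}, 2020. arXiv:1905.11877.

\bibitem{bh}
M.~R. Bridson and A.~Haefliger.
\emph{Metric Spaces of Non-Positive Curvature}.
Springer, 1999.

\bibitem{bklls}
S.~Bubeck, B.~Klartag, Y.~T. Lee, Y.~Li, and M.~Sellke.
Chasing nested convex bodies nearly optimally.
In \emph{Proc. SODA}, 2020. arXiv:1811.00999.

\bibitem{cn}
W.-P. Chin and S.~Ntafos.
Shortest watchman routes in simple polygons.
\emph{Discrete Comput. Geom.}, 6:9--31, 1991.

\bibitem{dkp}
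X.~Deng, T.~Kameda, and C.~Papadimitriou.
How to learn an unknown environment I: The rectilinear case.
\emph{J. ACM}, 45:215--245, 1998.

\bibitem{delm}
M.~Dror, A.~Efrat, A.~Lubiw, and J.~S.~B. Mitchell.
Touring a sequence of polygons.
In \emph{Proc. STOC}, 2003.

\bibitem{fl}
J.~Friedman and N.~Linial.
On convex body chasing.
\emph{Discrete Comput. Geom.}, 9:293--321, 1993.

\bibitem{ghk}
R.~Georges, F.~Hoffmann, and K.~Kriegel.
Online exploration of polygons with holes.
arXiv:1207.0240, 2012.

\bibitem{hil}
R.~Hagius, C.~Icking, and E.~Langetepe.
Lower bounds for the polygon exploration problem.
In \emph{Abstracts 20th European Workshop Comput. Geom.}, 2004.

\bibitem{hikk97}
F.~Hoffmann, C.~Icking, R.~Klein, and K.~Kriegel.
A competitive strategy for learning a polygon.
In \emph{Proc. SODA}, 1997.

\bibitem{hikk01}
F.~Hoffmann, C.~Icking, R.~Klein, and K.~Kriegel.
The polygon exploration problem.
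\emph{SIAM J. Comput.}, 31:577--600, 2001.

\bibitem{kl}
J.~M. Kleinberg.
On-line search in a simple polygon.
In \emph{Proc. SODA}, 1994.

\bibitem{ma}
U.~F. Mayer.
Gradient flows on nonpositively curved metric spaces and harmonic maps.
\emph{Comm. Anal. Geom.}, 6:199--253, 1998.

\bibitem{se}
M.~Sellke.
Chasing convex bodies optimally.
In \emph{Proc. SODA}, 2020. arXiv:1905.11968.

\bibitem{st}
K.-T. Sturm.
Probability measures on metric spaces of nonpositive curvature.
\emph{Contemp. Math.}, 338:357--390, 2003.

\bibitem{tw}
X.~Tan and Q.~Wei.
An improved on-line strategy for exploring unknown polygons.
In \emph{Proc. COCOA}, 2015.

\end{thebibliography}

\end{document}
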